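\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{thms}{Theorem}[section]
\newtheorem{lms}[thms]{Lemma}
\newtheorem{props}[thms]{Proposition}
\newtheorem{cors}[thms]{Corollary}
\theoremstyle{definition}
\newtheorem{dfs}[thms]{Definition}
\newtheorem{rems}[thms]{Remark}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\rank}{\mathrm{rank}}

\begin{document}

\title[The Jiang-Su algebra and its building blocks]{The Jiang-Su algebra need not embed when all of its building blocks do}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jiang-Su algebra, dimension drop algebras, Cuntz semigroup, divisibility}
\subjclass[2020]{Primary 46L35, Secondary 46L80}

\begin{abstract}
We construct a simple unital AH algebra with a unique trace which contains, unitally, the $2^n \times 2^n$ matrices for every $n$ and every prime dimension drop algebra, but which does not contain the Jiang-Su algebra $\Z$. This answers in the negative a question of R{\o}rdam and Winter from 2008, who asked whether divisibility of the unit in the Cuntz semigroup forces a unital embedding of $\Z$. In fact, the stabilisation of our algebra has no nonzero $\Z$-stable subalgebra.

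It follows that a unital copy of $\Z$ need not descend from an ultrapower, and that a $\Z$-stable morphism need not factor through a $\Z$-stable algebra. The obstruction is a mod $2$ Chern class on a product of spaces of representations of matrix algebras.
\end{abstract}

\maketitle

\section{Introduction}

Tensorial absorption of the Jiang-Su algebra $\Z$ (\cite{JS}) is the regularity property on which the classification of simple nuclear C$^*$-algebras rests. A more basic question, and one which is less well understood, asks which unital C$^*$-algebras contain a unital copy of $\Z$. Elliott and R{\o}rdam showed that algebras of real rank zero do, provided that they have no finite-dimensional representations (\cite{ER}), and Robert reduced the case of stable rank one to a problem about Cuntz semigroups (\cite{Rob}). On the other side, Dadarlat, Hirshberg, Toms and Winter found a simple unital infinite-dimensional AH algebra with no unital copy of $\Z$ (\cite{DHTW}; see also \cite{RR}). Their obstruction already rules out the prime dimension drop algebras $\mathrm{I}_{p,q}$ of which $\Z$ is an inductive limit. This article concerns the passage from these building blocks to $\Z$ itself.

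Consider the following condition on a unital C$^*$-algebra $A$, with Cuntz semigroup $W(A)$:
\begin{enumerate}
\item[(D)] for every $n \in \mathbb{N}$ there is $x \in W(A)$ such that $nx \leq [1_A] \leq (n+1)x$.
\end{enumerate}
It holds whenever each $\mathrm{I}_{n,n+1}$ maps unitally to $A$ (\cite[Proposition 5.1]{RW}), and so whenever $A$ contains $\Z$ unitally. R{\o}rdam and Winter asked whether, conversely, (D) yields a unital embedding of $\Z$ (\cite[Question 5.3]{RW}). For infinite tensor powers the answer is yes. Dadarlat and Toms proved that $A^{\otimes \infty}$ is $\Z$-stable as soon as it contains, unitally, a subhomogeneous algebra without characters (\cite{DT}), and a recent preprint obtains this conclusion for every unital separable $A$ without characters (\cite{O}). We show that in general the answer is no, even under a much stronger hypothesis than (D).

\begin{thms}\label{main}
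There is a simple unital AH algebra
\[
B = \lim_{n \to \infty} \M_{2^n}(\mathrm{C}(X_n)), \qquad \dim(X_n) < 2^{n+1},
\]
with a unique tracial state, for which the following statements hold:
\begin{enumerate}
\item[(i)] $B$ contains, unitally, $\M_{2^n}$ for every $n$ and $\mathrm{I}_{p,q}$ for all relatively prime $p,q>1$, and it satisfies {\rm (D)};
\item[(ii)] if $C$ is a C$^*$-algebra whose Cuntz semigroup is almost divisible, for instance a $\Z$-stable C$^*$-algebra, then every $*$-homomorphism $C \to B \otimes \K$ is zero.
\end{enumerate}
In particular, $\Z$ does not embed into $B$.
\end{thms}

\noindent
Almost divisibility is recalled in Section 2. The linear growth of $\dim(X_n)$ relative to the matrix size cannot be improved to slow dimension growth, since that would make $B$ itself $\Z$-stable (\cite{T}, \cite{W}). The slope, however, can be made as small as we please (Corollary \ref{slope}).

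Our approach has a point of contact with \cite{DT}. There, maps out of a building block are controlled through the topology of its space of $k$-dimensional representations, and what matters is how the degree of an obstruction compares with $k$. The spaces $\mathrm{Hom}_1(\mathrm{I}_{p,q}; \M_k)$ are shown to have no homotopy in degrees below a small multiple of $k$, and tensor powers are used to reach this range. We also work with spaces of representations, but in degrees where obstructions need not vanish. When $k$ is a power of two, the representation space $\mathrm{Hom}_1(\M_k; \M_k)$ carries a line bundle $L$ such that $L^{\oplus k}$ is trivial while $L^{\oplus (k-1)}$ has nonzero Euler class. We build the $X_n$ from these spaces. The first property of $L$ keeps the unit of $B$ divisible. The second lets an obstruction to dividing {\it half} of the unit survive every connecting map. The essential computation is Proposition \ref{chern}.

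Two ideas are borrowed. The connecting maps are those of Goodearl (\cite{G}), with the point evaluations twisted by line bundles as in Villadsen's algebras of the second type (\cite{V}). To refute divisibility we tensor with auxiliary vector bundles, a device used in \cite{HRW}, \cite{DHTW} and \cite{RR}. Here it is applied to a fraction of the unit, the unit itself being as divisible as that of the CAR algebra.

Theorem \ref{main} has the following consequences (see Section 6):
\begin{enumerate}
\item[(a)] the ultrapowers of $B$ contain $\Z$ unitally although $B$ does not, so no first-order condition characterises the existence of a unital embedding of $\Z$;
\item[(b)] there is a unital $\Z$-stable morphism between simple separable nuclear C$^*$-algebras which is not approximately unitarily equivalent to any map factoring through a $\Z$-stable algebra.
\end{enumerate}
The possibility of a factorisation as in (b) is raised by Schafhauser, Tikuisis and White in their discussion of embeddings of $\Z$ (\cite{STW}). They also ask whether unital embeddings of $\Z$ are unique, and Pagliero has recently shown that they are not (\cite{P}). Theorem \ref{main} is a counterpart to his result on the side of existence.

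Section 2 fixes notation. Section 3 contains the Chern class computation, and Section 4 the construction of $B$. In Section 5 we show that half of the unit of $B$ cannot be divided indefinitely. Theorem \ref{main} and its consequences are proved in Section 6, and Section 7 discusses the limits of the example.

\section{Preliminaries and notation}

\subsection{Conventions}
We write $\K$ for the compact operators and $\mathrm{Hom}_1(A;D)$ for the space of unital $*$-homomorphisms from $A$ to $D$. For relatively prime $p,q>1$,
\[
\mathrm{I}_{p,q} = \{ f \in \mathrm{C}([0,1]; \M_p \otimes \M_q) \ | \ f(0) \in \M_p \otimes 1_q, \ f(1) \in 1_p \otimes \M_q \}.
\]
Vector bundles are complex, $\theta_r$ is the trivial bundle of rank $r$, and $rE$ is the direct sum of $r$ copies of $E$. A bundle or cohomology class on one factor of a product keeps its name when pulled back to the product. All cohomology has coefficients in $\mathbb{F}_2$, and $c(E) = 1 + c_1(E) + \cdots$ is the total Chern class reduced mod $2$.

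\subsection{The Cuntz semigroup}\label{cuntz}
For positive $a,b \in A \otimes \K$, write $a \precsim b$ if $g_i^* b g_i \to a$ for some sequence $(g_i)$. The resulting ordered semigroup of classes $[a]$ is $\Cu(A)$, and $W(A)$ consists of the classes of matrices over $A$. We write $x \ll [a]$ if $x \leq [(a-\epsilon)_+]$ for some $\epsilon > 0$. We use the following standard facts (\cite[Lemma 2.2]{KR}, \cite{CEI}):
\begin{enumerate}
\item[(C1)] if $\|a-b\| < \epsilon$, then $(a-\epsilon)_+ \precsim b$;
\item[(C2)] $[a] = \sup_{\epsilon > 0} [(a-\epsilon)_+]$, the relation $\ll$ is compatible with addition, and a $*$-homomorphism $\pi$ induces an additive order preserving map $\Cu(\pi)$ which preserves $\ll$ and suprema of increasing sequences;
\item[(C3)] for projections, $\precsim$ is Murray--von Neumann subequivalence;
\item[(C4)] a tracial state $\tau$ on $A$ induces an additive order preserving map $d_\tau : \Cu(A) \to [0,\infty]$, $d_\tau([a]) = \lim_i (\tau \otimes \mathrm{Tr})(a^{1/i})$, which preserves suprema of increasing sequences.
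\end{enumerate}

\begin{dfs}
$\Cu(A)$ is {\it almost divisible} if, whenever $x' \ll x$ in $\Cu(A)$ and $n \in \mathbb{N}$, there is $z \in \Cu(A)$ with $nz \leq x$ and $x' \leq (n+1)z$.
\end{dfs}

\noindent
Every $\Z$-stable C$^*$-algebra, and in particular $\Z$, has an almost divisible Cuntz semigroup (see \cite[Chapter 7]{APT}). So, by definition, does every pure C$^*$-algebra.

\subsection{Representations of matrix algebras}\label{reps}
Every unital endomorphism of $\M_k$ is inner, so
\[
\mathrm{Hom}_1(\M_k; \M_k) = \mathrm{U}(k)/\mathbb{T} = \PU(k).
\]
We also write $\alpha$ for the amplification of $\alpha \in \PU(k)$ to $\M_s \otimes \M_k$. Let $L$ be the line bundle over $\PU(k)$ whose fibre at $\alpha$ is the range of $\alpha(e_{11})$.

Suppose that $a \in \M_s \otimes \M_k$ is positive and has rank $r$. The function $\alpha \mapsto \alpha(a)$ has finite spectrum, so it is Cuntz equivalent to its support projection. The bundle determined by this projection is isomorphic to $rL$. Indeed, the support of $a$ is a sum of $r$ minimal projections, each equivalent to $e_{11}$, and we may apply $\alpha$ to the partial isometries which implement these equivalences. Taking $a = 1_k$ gives
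\begin{equation}\label{trivial}
kL \cong \theta_k.
\end{equation}

\section{Chern classes over spaces of representations}

The following lemma is part of the computation of the cohomology of $\PU(k)$ in \cite{BB}. We include the short proof.

\begin{lms}\label{height}
Let $k \geq 2$ be a power of two, and put $y = c_1(L) \in H^2(\PU(k))$. Then $y^k = 0$ and $y^{k-1} \neq 0$.
\end{lms}

\begin{proof}
By (\ref{trivial}) we have $1 = (1+y)^k = 1 + y^k$, which is the first assertion.

The map $u \mapsto (\mathrm{Ad}\, u, ue_1)$ identifies $\mathrm{U}(k)$ with the unit circle bundle of $L$. The Borel construction of the free action of $\mathbb{T}$ on $\mathrm{U}(k)$ is therefore a fibration
\[
\mathrm{U}(k) \longrightarrow \PU(k) \longrightarrow B\mathbb{T},
\]
up to homotopy, in which the generator $\bar{y}$ of $H^*(B\mathbb{T})$ pulls back to $y$. This fibration is the frame bundle of the sum of $k$ copies of the universal line bundle. In its Serre spectral sequence the exterior generator of $H^*(\mathrm{U}(k))$ of degree $2i-1$ is thus transgressive, with transgression $\binom{k}{i}\bar{y}^i$. These binomial coefficients are even for $0<i<k$. By multiplicativity, the differentials $d_r$ vanish for $2 \leq r < 2k$. The class $\bar{y}^{k-1}$ can only be hit by a differential $d_r$ with $r \leq 2k-2$, so it survives.
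\end{proof}

From now on, set $k_n = 2^n$ for $n \geq 1$. Fix a finite CW structure on $\PU(k_n)$, and let $Y_n$ be its $2k_n$-skeleton, a connected finite complex. Let $L_n$ be the restriction of $L$ to $Y_n$, and put $y_n = c_1(L_n)$. Restriction to the $2k_n$-skeleton is injective on cohomology in degrees at most $2k_n$, whence
\begin{equation}\label{ring}
y_n^{k_n} = 0, \qquad y_n^{k_n - 1} \neq 0.
\end{equation}

Given $N > n \geq 1$, define a bundle over $Y_n \times \cdots \times Y_{N-1}$ by
\[
V_{n,N} = \theta_1 \oplus \bigoplus_{i=n}^{N-1} 2^{i-n} L_i.
\]
Its rank is $2^{N-n}$. By (\ref{trivial}), $k_n V_{n,N}$ is trivial. We now show that half of this trivial bundle is far from being unchanged when tensored with a line bundle, no matter how large $N$ is.

\begin{props}\label{chern}
Let $N > n \geq 1$, $k = k_n$, and $V = V_{n,N}$. Let $Y$ be a further copy of $Y_n$, and let $H$ be the corresponding copy of $L_n$. Then, over $Y_n \times \cdots \times Y_{N-1} \times Y$, the bundle $\frac{k}{2}(V \otimes H)$ is not isomorphic to a subbundle of $(k-1)V$.
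\end{props}

\begin{proof}
Put $j = k/2$, $y = y_n$, and $h = c_1(H)$. Then $j$ is a power of two, and $y^{2j} = h^{2j} = 0$. Suppose that
\[
j(V \otimes H) \oplus F \cong (2j-1)V
\]
for some bundle $F$. Then $\rank(F) = (j-1)2^{N-n}$, and
\begin{equation}\label{whitney}
c(V \otimes H)^j \, c(F) = c(V)^{2j-1}.
\end{equation}

Since we are in characteristic two,
\[
c(V \otimes H)^j = (1+h^j)(1+y^j+h^j) \prod_{i=n+1}^{N-1} (1+y_i+h)^{j2^{i-n}}.
\]
For $i > n$ the exponent $j2^{i-n}$ is a power of two which is at least $2j$, so $h$ may be deleted from the corresponding factor. For the first two factors we have
\[
(1+h^j)(1+y^j+h^j) = 1 + y^j + y^jh^j = (1+y)^j(1+y^jh^j).
\]
It follows that $c(V \otimes H)^j = c(V)^j(1+y^jh^j)$. The class $1+y^jh^j$ is its own inverse, so (\ref{whitney}) gives
\[
c(F) = (1+y^jh^j)\, c(V)^{j-1} = (1+y^jh^j)(1+y)^{j-1} \prod_{i=n+1}^{N-1} (1+y_i)^{(j-1)2^{i-n}}.
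\]
When this product is expanded there is exactly one term of highest degree, namely
\[
h^j \, y^{2j-1} \prod_{i=n+1}^{N-1} y_i^{(j-1)2^{i-n}}.
\]
We have $j < k_n$, $2j-1 < k_n$, and $(j-1)2^{i-n} < k_i$, so this term is nonzero by (\ref{ring}) and the K\"unneth formula. It is the Chern class of $F$ with index
\[
2j + (j-1)(2^{N-n}-1) = \rank(F) + j + 1.
\]
But the Chern classes of a bundle vanish above its rank, a contradiction.
\end{proof}

\section{Twisting the point evaluations}

Let $X_1$ be a point, and put
\[
X_{n+1} = X_n \times Y_n, \qquad B_n = \mathrm{C}(X_n; \M_{k_n}).
\]
Each $X_n$ is a connected finite complex, and
\[
\dim(X_n) \leq 2(k_1 + \cdots + k_{n-1}) < 2k_n.
\]
Choose a sequence in $\prod_{i \geq 1} Y_i$ all of whose tails are dense, and let $\zeta_n \in X_n$ be the projection of its $n^{\mathrm{th}}$ term. For each $n$, the projections of $\zeta_n, \zeta_{n+1}, \ldots$ to $X_n$ are then dense in $X_n$.

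A point of $Y_n$ is a representation of $\M_{k_n}$, so we may define a unital injective $*$-homomorphism $\gamma_n : B_n \to B_{n+1}$ by
\[
\gamma_n(f)(\xi,\alpha) = \left( \begin{array}{cc} f(\xi) & 0 \\ 0 & \alpha(f(\zeta_n)) \end{array} \right), \qquad \xi \in X_n, \ \alpha \in Y_n.
\]
Set $B = \lim_{n \to \infty}(B_n,\gamma_n)$, and regard each $B_n$ as a subalgebra of $B$. Write $\gamma_{n,N} : B_n \to B_N$ for the composed connecting map, and also for its matrix amplifications. For $f \in \M_s(B_n)$ and $N>n$ we have
\begin{equation}\label{formula}
\gamma_{n,N}(f)(\xi,\alpha_n,\ldots,\alpha_{N-1}) = f(\xi) \oplus \bigoplus_{i=n}^{N-1} \alpha_i\big(\gamma_{n,i}(f)(\zeta_i)\big).
\end{equation}
By induction, every value of $\gamma_{n,N}(f)$ is unitarily equivalent to a direct sum of $2^{N-n}$ values of $f$. Observe also that the unitary equivalence class of each summand in (\ref{formula}), apart from the first, does not depend on the point of $X_N$.

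\begin{lms}\label{simple}
The algebra $B$ is simple and has a unique tracial state $\tau$. If $f \in \M_s(B_n)$ is positive and $N > n$, then
\begin{equation}\label{ranks}
\left| \frac{\rank\big(\gamma_{n,N}(f)(\eta)\big)}{k_N} - d_\tau([f]) \right| \leq s\,2^{n-N}, \qquad \forall \eta \in X_N.
\end{equation}
\end{lms}

\begin{proof}
A nonzero closed ideal of $B$ contains a nonzero element $f$ of some $B_n$. There is $i \geq n$ such that $f$ does not vanish at the projection of $\zeta_i$, and so $\gamma_{n,i}(f)(\zeta_i) \neq 0$. Then $\gamma_{n,i+1}(f)$ vanishes nowhere on $X_{i+1}$, and is full in $B_{i+1}$. Thus $B$ is simple.

As a unital inductive limit of algebras with tracial states, $B$ has a tracial state. The restriction of any such state to $B_N$ is given by integrating the normalised trace against a probability measure on $X_N$. For $f \in B_n$, the normalised traces of any two values of $\gamma_{n,N}(f)$ differ by at most $2\|f\|2^{n-N}$, by the observation following (\ref{formula}). Letting $N \to \infty$, we see that all tracial states agree on $f$.

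Finally, let $f \in \M_s(B_n)$ be positive. By the same observation, the ranks of any two values of $\gamma_{n,N}(f)$ differ by at most $sk_n$. Since $k_N d_\tau([f])$ is an average of these ranks, (\ref{ranks}) follows.
\end{proof}

The next lemma connects $B$ with the bundles of Section 3.

\begin{lms}\label{bundles}
Let $f \in \M_s(B_n)$ be positive, and suppose that $r \leq \rank(f(\xi)) \leq R$ for all $\xi \in X_n$. For $N>n$, the restriction of $\gamma_{n,N}(f)$ to
\[
\{\zeta_n\} \times Y_n \times \cdots \times Y_{N-1} \subseteq X_N
\]
is Cuntz equivalent to a projection whose bundle $E$ satisfies, up to isomorphism,
\[
rV_{n,N} \subseteq E \subseteq RV_{n,N}.
\]
\end{lms}

\begin{proof}
By (\ref{formula}) and Subsection \ref{reps}, we may take
\[
E = \theta_{r_*} \oplus \bigoplus_{i=n}^{N-1} r_i L_i,
\]
where $r_*$ is the rank of $f(\zeta_n)$ and $r_i$ is the rank of $\gamma_{n,i}(f)(\zeta_i)$. We have $r \leq r_* \leq R$. Since $r_i$ is the sum of the ranks of $2^{i-n}$ values of $f$, we also have $2^{i-n}r \leq r_i \leq 2^{i-n}R$.
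\end{proof}

\section{An obstruction to divisibility}

An element of $\Cu(B)$ which is a multiple of $k_n$ is unchanged upon tensoring with the line bundle $H$, because $k_nH$ is trivial. Comparing this with Proposition \ref{chern} gives the following result. No assumption is made on the form of $x$; in particular, it need not be the class of a projection.

\begin{thms}\label{obstruct}
Let $u,v,w \in \Cu(B)$ satisfy
\[
v \ll w, \qquad d_\tau(u) > 1/2, \qquad d_\tau(w) < 1.
\]
Then there is $k \in \mathbb{N}$ such that no $x \in \Cu(B)$ satisfies $u \leq kx \leq v$.
\end{thms}

\begin{proof}
We first move to a finite stage. Given a positive $f \in B \otimes \K$ and $\delta > 0$, choose a positive $f'$ in some $\M_s(B_m)$ with $\|f-f'\| < \delta$. By (C1),
\[
(f-2\delta)_+ \precsim (f'-\delta)_+ \precsim f.
\]
Apply this, with $\delta$ small, to representatives of $u$ and of $w$. Using (C2) and (C4), we obtain positive elements $a,b$ of some $\M_s(B_m)$ and $\epsilon > 0$ such that
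\[
[a] \leq u, \qquad d_\tau([(a-\epsilon)_+]) > 1/2, \qquad v \leq [b] \leq w.
\]
In particular $d_\tau([b]) < 1$. Replace $a$ and $b$ by their images in $\M_s(B_n)$, and put $k = k_n$. By (\ref{ranks}), we may choose $n$ so large that
\begin{equation}\label{window}
\rank\big((a(\xi)-\epsilon)_+\big) \geq k/2, \qquad \rank(b(\xi)) \leq k-1, \qquad \forall \xi \in X_n.
\end{equation}
We claim that this $k$ has the required property.

Suppose instead that $u \leq k[f] \leq v$ for some positive $f \in B \otimes \K$, so that
\[
[a] \leq k[f] \leq [b].
\]
Let $Y$ and $H$ be as in Proposition \ref{chern}. Let $e_H, e \in \mathrm{C}(Y;\M_k)$ be projections corresponding to $H$ and $\theta_1$, respectively. By (\ref{trivial}), the direct sum of $k$ copies of $e_H$ is Murray--von Neumann equivalent to the direct sum of $k$ copies of $e$. Tensoring with a fixed projection preserves Cuntz subequivalence, so in $\Cu(B \otimes \mathrm{C}(Y))$ we have
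\[
[a \otimes e_H] \leq k[f \otimes e_H] = k[f \otimes e] \leq [b \otimes e].
\]

The element $f$ has now been eliminated. Both $a \otimes e_H$ and $b \otimes e$ lie in $\M_{sk}(B \otimes \mathrm{C}(Y))$, so this algebra contains an element $g$ with
\[
\| a \otimes e_H - g^*(b \otimes e)g \| < \epsilon.
\]
After a small perturbation, $g \in \M_{sk}(B_N \otimes \mathrm{C}(Y))$ for some $N > n$. Since $e_H$ is a projection, (C1) gives
\[
\gamma_{n,N}\big((a-\epsilon)_+\big) \otimes e_H \precsim \gamma_{n,N}(b) \otimes e
\]
as matrices over $\mathrm{C}(X_N \times Y)$. Restrict this relation to
\[
\{\zeta_n\} \times Y_n \times \cdots \times Y_{N-1} \times Y.
\]
By (\ref{window}) and Lemma \ref{bundles}, the left side dominates a projection corresponding to $\frac{k}{2}(V_{n,N} \otimes H)$, and the right side is dominated by one corresponding to $(k-1)V_{n,N}$. By (C3), the first bundle is isomorphic to a subbundle of the second. This contradicts Proposition \ref{chern}.
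\end{proof}

\begin{rems}
The hypothesis $d_\tau(w)<1$ is what keeps the unit out of this argument. The integer $k$ is chosen after $u$, $v$ and $w$, so the theorem does not prevent $B$ from containing large matrix algebras. It says that a subdivision of the unit, once chosen, can be refined only a bounded number of times.
\end{rems}

\section{Maps into $B$}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Simplicity, uniqueness of the trace, and the bound on $\dim(X_n)$ were established in Section 4.

(i) The constant functions form a unital copy of $\M_{2^n}$ in $B_n$. Given $m \in \mathbb{N}$, choose $n$ with $k_n \geq m(m+1)$, and let $x$ be the class of a constant projection in $B_n$ of rank $\lfloor k_n/m \rfloor$. Since
\[
m \lfloor k_n/m \rfloor \leq k_n \leq (m+1) \lfloor k_n/m \rfloor,
\]
we have $mx \leq [1_B] \leq (m+1)x$. This proves (D).

Now let $p,q>1$ be relatively prime. For $n \geq 2$ sufficiently large, $k_n - pq$ is a nonnegative integral combination of $p$ and $q$. A direct sum of the irreducible representations of $\mathrm{I}_{p,q}$ at $0$ and $1$ then provides a unital representation $\rho$ of dimension $k_n - pq$. As $X_n$ is a connected compact metric space with more than one point, there is a continuous surjection $t : X_n \to [0,1]$. The map $f \mapsto (f \circ t) \oplus \rho(f)$ is a unital embedding of $\mathrm{I}_{p,q}$ into $B_n$.

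(ii) Suppose that $\Cu(C)$ is almost divisible and that $\pi : C \to B \otimes \K$ is nonzero. Put $\lambda = d_\tau \circ \Cu(\pi)$. Choose a positive $f \in C$ with $\pi(f) \neq 0$. The trace $\tau$ is faithful, and $(\pi(f)-\delta)_+$ is Cuntz below a matrix over $B$ for every $\delta>0$. For small $\delta$, the classes $x_0' = [(f-2\delta)_+]$ and $x_0 = [(f-\delta)_+]$ therefore satisfy
\[
x_0' \ll x_0, \qquad 0 < \lambda(x_0') \leq \lambda(x_0) < \infty.
\]
Choose $m > 10\lambda(x_0)$, and use almost divisibility to find $x_1$ with $mx_1 \leq x_0$ and $x_0' \leq (m+1)x_1$. Then $t := \lambda(x_1)$ lies in $(0,1/10)$. By (C2) and (C4), there are $x_3 \ll x_2 \ll x_1$ with $\lambda(x_3) > 3t/4$.

Let $l$ be the largest integer with $(l+1)t < 1$. Then $lt \geq 1-2t > 4/5$. Let $u$, $v$, and $w$ be the images under $\Cu(\pi)$ of
\[
lx_3, \qquad (l+1)x_2, \qquad (l+1)x_1,
\]
respectively. We have $v \ll w$, $d_\tau(u) > 3/5$, and $d_\tau(w) < 1$. Let $k$ be the integer provided by Theorem \ref{obstruct}.

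A second use of almost divisibility gives $z \in \Cu(C)$ with
\[
kl\,z \leq x_2, \qquad x_3 \leq (kl+1)z.
\]
Since $l(kl+1) \leq (l+1)kl$, it follows that
\[
lx_3 \leq k \cdot l(l+1)z \leq (l+1)x_2.
\]
The image $x$ of $l(l+1)z$ in $\Cu(B)$ thus satisfies $u \leq kx \leq v$, contrary to the choice of $k$.
\end{proof}

\subsection{Consequences}
We now justify statements (a) and (b) of the introduction. Let $B_\infty = \ell^\infty(B)/c_0(B)$, and let $B_\omega$ be the ultrapower of $B$ along a free ultrafilter on $\mathbb{N}$.

\begin{enumerate}
\item[(a)] Compose the trace preserving conditional expectation $\M_{2^\infty} \to \M_{2^n}$ with a unital embedding $\M_{2^n} \to B$. These unital completely positive maps are asymptotically multiplicative, and so define unital embeddings of $\M_{2^\infty}$ into $B_\infty$ and $B_\omega$. The algebra $\M_{2^\infty}$ is $\Z$-stable (\cite{JS}), so $B_\infty$ and $B_\omega$ contain $\Z$ unitally. By \L o\'s's theorem, $B$ and $B_\omega$ are elementarily equivalent, and only the second contains $\Z$.

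\item[(b)] A unital $*$-homomorphism $\phi : A \to B$ is called {\it $\Z$-stable} if $\Z$ embeds unitally into $B_\infty \cap \phi(A)'$. By (a), the unital map $\mathbb{C} \to B$ is $\Z$-stable. By Theorem \ref{main}(ii), every $*$-homomorphism into $B$ which factors through a $\Z$-stable algebra is zero. The unital map $\mathbb{C} \to B$ is therefore not even a pointwise limit of such maps.
\end{enumerate}

\section{Concluding remarks}

A simple unital infinite-dimensional AH algebra with slow dimension growth is $\Z$-stable (\cite{T}, \cite{W}). Our example lies as close to this class as one could ask.

\begin{cors}\label{slope}
For every $\epsilon > 0$ there is a simple unital monotracial AH algebra $A = \lim_{n \to \infty} \M_{r_n}(\mathrm{C}(X_n))$ such that $\dim(X_n) < \epsilon r_n$ for all $n$, statements {\rm (i)} and {\rm (ii)} of Theorem \ref{main} hold for $A$, and $A \otimes A$ is $\Z$-stable.
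\end{cors}

\begin{proof}
Take $A = \M_s(B)$ with $s > 2/\epsilon$, so that $r_n = sk_n$. Statement (i) holds because $A$ contains $B$ unitally, and (ii) because $A \otimes \K \cong B \otimes \K$. The simple algebra $A \otimes A$ is the limit of the algebras $\M_{r_n^2}(\mathrm{C}(X_n \times X_n))$. Since $\dim(X_n \times X_n)/r_n^2 \to 0$, it has slow dimension growth.
\end{proof}

Thus the step from dimension drop algebras to $\Z$, which is available in \cite{DT} because an infinite tensor power has room for commuting copies, can fail for an algebra whose tensor square is already $\Z$-stable.

Our argument uses in an essential way that the matrix sizes are powers of a single prime, since otherwise the height of the class $y$ in Lemma \ref{height} is smaller than $k$. We do not know whether a unital C$^*$-algebra which contains $\M_k$ unitally for {\it every} $k$ must contain $\Z$.

\end{document}
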